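\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\io}{\iota}
\newcommand{\om}{\omega}
\newcommand{\de}{\Delta}
\newcommand{\vfi}{\varphi}
\newcommand{\la}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}

\begin{document}

\begin{center}
{\LARGE\bf The existence of Haar weights\\[1ex] on quantum groups}

\bigskip

{\bf Claude. Autonomous unpublished manuscript}
\end{center}

\bigskip

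\subsection*{Abstract}
We show that the Haar weights of a locally compact quantum group need not be
postulated. First we give axioms on the von Neumann algebra level that mention
no weight, and construct both Haar weights from them. Then we prove that a
multiplicative unitary comes from a locally compact quantum group if and only if
its antipode and its dual antipode are $\si$-weakly closable. In particular, the
quantum group of every manageable or modular multiplicative unitary has Haar
weights.

\section*{Introduction}

Kustermans and Vaes \cite{KV2} call $(M,\de)$ a \emph{von Neumann algebraic
quantum group} if $M$ is a von Neumann algebra, $\de : M \to M \ot M$ is a
coassociative normal unital $^*$-homomorphism, and there are normal semi-finite
faithful (n.s.f.) weights $\vfi$ and $\psi$ on $M$ such that
$$\vfi((\om \ot \io)\de(x)) = \om(1)\vfi(x), \qquad
\psi((\io \ot \om)\de(y)) = \om(1)\psi(y)$$
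for all $\om \in M_*^+$ and all $x,y \in M^+$ with $\vfi(x),\psi(y) < \infty$.
They prove that such a pair contains a canonical reduced C$^*$-algebraic quantum
group in the sense of \cite{KV1}. This corresponds to Weil's theorem, which
recovers the topology of a group from an invariant measure. For groups, Mackey
\cite{Mac} went further: a standard Borel group with a quasi-invariant measure
is already locally compact, so the Haar measure is part of the conclusion. The
general definitions of a locally compact quantum group \cite{KV1,KV2,MNW} all
assume a Haar weight.

\smallskip

A second approach starts from a multiplicative unitary \cite{BS}. Some hypothesis
is needed here, since there are multiplicative unitaries that do not come from a
quantum group \cite{BSV}. Woronowicz \cite{W1} introduced manageability, later
relaxed to modularity \cite{SW1}, and derived from it a C$^*$-algebra, a
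comultiplication and an antipode with a polar decomposition. Whether Haar weights
always exist in this setting has remained open; see \cite{PS}. They are known to
exist in special classes, such as the compact, discrete and commutative ones
\cite{BS}, and they have been constructed for individual families, from
\cite{VD} to the recent \cite{DJM}. The closest general result known to us is
due to Woronowicz \cite{W2}. He shows that a certain trace formula always defines
an invariant weight. This weight can however be infinite on every non-zero
positive element; see the introduction of \cite{SW2}.

\smallskip

Our first goal is a quantum version of Mackey's theorem. We replace the two
weights in the definition above by an antipode with a polar decomposition and a
corepresentation that implements $\de$. We show that the weights then exist
(theorem \ref{thm.haar}), and we obtain a formula for them.

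\smallskip

Our second goal is to remove the polar decomposition from the hypotheses as well.
We prove that a multiplicative unitary $W$ comes from a locally compact quantum
group if and only if both maps
$$(\io \ot \om)(W) \mapsto (\io \ot \om)(W^*), \qquad
(\om \ot \io)(W^*) \mapsto (\om \ot \io)(W)$$
are well defined and $\si$-weakly closable (theorem \ref{thm.closable}). No
positive operator and no regularity is assumed. This answers the question above
affirmatively (corollary \ref{cor.modular}). We do not decide whether closability
follows from the mere self-adjointness of the $\si$-weak closures of the two legs
of $W$.

\smallskip

The invariant weight we start from is a variant of Woronowicz's trace formula.
The new point is to define it on $B(K) \ot M$ instead of $M$, where it is
semi-finite for an elementary reason. We then show that its modular group
preserves $B(K) \ot 1$. This provides a corner isomorphic to $M$ on which the
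weight is still semi-finite. Other borrowed arguments are credited where they
occur.

\bigskip

Before starting we fix notation and recall some facts on analytic continuation.

\smallskip

Inner products are linear in the first variable, $\om_{\xi,\eta} = \langle \,
\cdot \, \xi,\eta \rangle$ and $\bar\om(x) = \overline{\om(x^*)}$. We write $\io$
for identity maps, and $\chi$ and $\Sigma$ for the flips of algebras and of
Hilbert spaces. Representations are normal and unital. Hilbert spaces need not be
separable. References to \cite{KV2} use the numbering of its arXiv version. If
$(e_k)$ is an orthonormal basis of the space in the first leg, then, strongly,
\begin{equation}\label{slice}
(\om_{\xi,\eta} \ot \io)(XY) = \sum_k (\om_{e_k,\eta} \ot \io)(X)\,
(\om_{\xi,e_k} \ot \io)(Y). \tag{P}
\end{equation}

The transposition $\top : B(K) \to B(\bar K)$ is the $^*$-anti-isomorphism given
by $b^\top \bar\xi = \overline{b^*\xi}$. We identify the Hilbert--Schmidt
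operators $K \to L$ with $L \ot \bar K$, so that $X \mapsto aXb$ becomes $a \ot
b^\top$. For a strictly positive operator $Q$ in $K$, let $\Tr_Q$ be the normal
weight on $B(K)$ with density $Q$. If $a : K \to L$ is bounded, then
$\Tr_Q(a^*a)$ is finite exactly when $aQ^{1/2}$ extends to a Hilbert--Schmidt
operator. In that case it is the square of the Hilbert--Schmidt norm.

For a weight $\vfi$ we put $\cN_\vfi = \{x \mid \vfi(x^*x) < \infty\}$. If $\vfi$
is n.s.f.\ and $e$ is entire analytic for its modular group, then $\cN_\vfi \, e
\subseteq \cN_\vfi$; see \cite{Tak}.

Let $\tau$ be a $\si$-weakly continuous one-parameter group of automorphisms of
$M$. Denote by $\cA$ the dense subspace of those $\om \in M_*$ for which $t
\mapsto \om\tau_t$ extends to an entire function $z \mapsto \om_z$. We have
$(\om_z)_{z'} = \om_{z+z'}$ and $\overline{\om_z} = (\bar\om)_{\bar z}$. The
analytic continuation $\tau_z$ is $\si$-weakly closed and multiplicative. We use
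two standard descriptions of its graph \cite{CZ}. Let $x,y \in M$.
\begin{enumerate}
\item[(A)] We have $x \in D(\tau_z)$ and $\tau_z(x) = y$ if and only if
$\om_z(x) = \om(y)$ for all $\om \in \cA$.
\item[(B)] If $\tau_t = \Ad Q^{it}$, then $x \in D(\tau_{-i/2})$ and
$\tau_{-i/2}(x) = y$ if and only if $yQ^{1/2} \subseteq Q^{1/2}x$.
\end{enumerate}

\section{Measurable quantum groups}

In this section we state the axioms and draw their first consequences. They are
modelled on $M = L^\infty(G,\mu)$ for a Borel group $G$ with a quasi-invariant
measure $\mu$. In that example $R$ is the inversion, $\tau$ is trivial, and $W$
is the translation representation on $L^2(G,\mu)$, made unitary by
Radon--Nikodym derivatives.

\begin{definition}\label{def.meas}
Let $M \subseteq B(H)$ be a non-zero von Neumann algebra with a coassociative
normal unital $^*$-homomorphism $\de : M \to M \ot M$. We call $(M,\de)$ a
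measurable quantum group if the following exist.
\begin{enumerate}
\item An involutive $^*$-anti-automorphism $R$ of $M$ and a $\si$-weakly
continuous one-parameter group $\tau$ of automorphisms of $M$ such that
$$R\tau_t = \tau_t R, \qquad \de\tau_t = (\tau_t \ot \tau_t)\de, \qquad
\de R = \chi(R \ot R)\de .$$
\item A unitary $W \in M \ot B(H)$ such that $(\de \ot \io)(W) = W_{13}W_{23}$
and $\de(x) = W^*(1 \ot x)W$ for all $x \in M$.
\end{enumerate}
Writing $S = R\tau_{-i/2}$, we require moreover:
\begin{enumerate}
\item[(3)] For all $\mu \in B(H)_*$, we have $(\io \ot \mu)(W) \in D(S)$ and
$S((\io \ot \mu)(W)) = (\io \ot \mu)(W^*)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm.haar}
Every measurable quantum group is a von Neumann algebraic quantum group.
Conversely, every von Neumann algebraic quantum group in standard form is a
measurable quantum group.
\end{theorem}

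The converse statement is contained in section 1 of \cite{KV2} and the remarks
before its proposition 2.4. The first statement will be proved in section
\ref{sec.haar}. Until then we fix a measurable quantum group and use the notation
of definition \ref{def.meas}.

\medskip

Call a unitary $X \in M \ot B(L)$ \emph{compatible} if it satisfies condition (3)
in place of $W$. By (A), this is equivalent to
\begin{equation}\label{compat}
(\om \ot \io)(X^*) = ((\om R)_{-i/2} \ot \io)(X) \qquad \text{for all } \om \in \cA .
\end{equation}
In particular, it suffices to check (3) for a family of functionals $\mu$ that
separates $B(L)$. We put $X^c = (R \ot \top)(X)$. This is a unitary in $M \ot
B(\bar L)$, because $R \ot \top$ is a $^*$-anti-isomorphism.

\begin{lemma}\label{lem.compat}
If $X$ and $Y$ are compatible, then so are $X^c$, $(\tau_s \ot \io)(X)$ and
$X_{12}Y_{13}$. Moreover, for $\om \in \cA$,
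$$(\om \ot \io)(X)^* = ((\bar\om R)_{-i/2} \ot \io)(X), \qquad
(\om \ot \io)(X^*)^* = ((\bar\om R)_{i/2} \ot \io)(X^*).$$
\end{lemma}
\begin{proof}
The first two unitaries are compatible because $S$ commutes with $R$ and
$\tau_s$. For $X_{12}Y_{13}$, slice with product functionals and use that $S$ is
anti-multiplicative. The two formulas are equation (\ref{compat}) applied to
$\bar\om$ and to $(\bar\om R)_{i/2}$.
\end{proof}

We also need a right-handed version of $W$ on which $\tau$ is implemented. The
amplification by $L^2(\R)$ below is adapted from \cite{SW1}.

\begin{proposition}\label{prop.V}
There exist a faithful representation $\pi$ of $M$ on a Hilbert space $K$, a
strictly positive operator $Q$ in $K$ and a unitary $V \in B(K) \ot M$ with the
following properties.
\begin{enumerate}
\item $(\io \ot \de)(V) = V_{12}V_{13}$ and
$(\pi \ot \io)\de(x) = V(\pi(x) \ot 1)V^*$ for $x \in M$.
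\item $Q^{it}\pi(x)Q^{-it} = \pi(\tau_t(x))$ and
$(\Ad Q^{it} \ot \tau_t)(V) = V$.
\item $\chi(V)$ is compatible.
\item $(\io \ot \om)(V)\,Q^{1/2} \subseteq Q^{1/2}\,(\io \ot \om R)(V^*)$ for all
$\om \in M_*$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\pi_0(x) = R(x)^\top$ and $V_0 = \chi(W^c)$. Applying $R \ot R \ot \top$ to
$(\de \ot \io)(W) = W_{13}W_{23}$ gives $(\de \ot \io)(W^c) = W^c_{13}W^c_{23}$.
Applying $R \ot \top$ to $\de(R(x)) = W^*(1 \ot R(x))W$ gives
$$(\io \ot \pi_0)\chi\de(x) = W^c(1 \ot \pi_0(x))(W^c)^*.$$
So $\pi_0$ and $V_0$ satisfy (1). By lemma \ref{lem.compat}, $V_0$ satisfies (3).

Now let $K = L^2(\R,\bar H)$ and $(Q^{it}f)(s) = f(s+t)$. Let $\pi(x)$ and $V$ be
the operators defined by the bounded strongly$^*$ continuous functions
$$s \mapsto \pi_0(\tau_s(x)), \qquad s \mapsto (\io \ot \tau_{-s})(V_0).$$
Property (2) is immediate. The equations in (1) hold for every $s$, because
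$\de\tau_s = (\tau_s \ot \tau_s)\de$. Equation (\ref{compat}) holds for every $s$
by lemma \ref{lem.compat}, and this gives (3).

Let $\om \in \cA$. By (2),
$$Q^{it}(\io \ot \om R)(V^*)Q^{-it} = (\io \ot (\om R)_{-t})(V^*).$$
The right hand side is entire in $t$. By (3), its value at $t = -i/2$ is $(\io
\ot \om)(V)$. So (4) holds for $\om \in \cA$ by (B). It extends to all $\om \in
M_*$ because $Q^{1/2}$ is closed.
\end{proof}

We fix such $K$, $\pi$, $Q$ and $V$. The next orthogonality relation is the
source of all finiteness in this paper.

\begin{lemma}\label{lem.HS}
Let $\xi \in D(Q^{1/2})$ and $\zeta \in H$. The map
$$D(Q^{1/2}) \to H : f \mapsto (\om_{Q^{1/2}f,\xi}\,\pi \ot \io)(W^*)\,\zeta$$
extends to a Hilbert--Schmidt operator $C(\xi,\zeta) : K \to H$ with
Hilbert--Schmidt norm $\|Q^{1/2}\xi\|\,\|\zeta\|$.
\end{lemma}
\begin{proof}
Let $\mu \in B(H)_*$ and $b = R((\io \ot \mu)(W))$. Then $\tau_{-i/2}(b) = (\io
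\ot \mu)(W^*)$, so by (B),
$$\langle \pi((\io \ot \mu)(W^*))Q^{1/2}f,\xi \rangle =
\langle \pi(b)f,Q^{1/2}\xi \rangle =
\langle \pi^c((\io \ot \mu)(W))\,\overline{Q^{1/2}\xi},\bar f \rangle ,$$
where $\pi^c(x) = \pi(R(x))^\top$. Note that $\pi^c$ is a representation of $M$
on $\bar K$. Hence, for all $\zeta' \in H$,
$$\langle (\om_{Q^{1/2}f,\xi}\,\pi \ot \io)(W^*)\zeta,\zeta' \rangle =
\langle (\pi^c \ot \io)(W)(\overline{Q^{1/2}\xi} \ot \zeta), \bar f \ot \zeta' \rangle .$$
The result follows because $(\pi^c \ot \io)(W)$ is unitary.
\end{proof}

For modular multiplicative unitaries the following lemma is in \cite{MRW}.

\begin{lemma}\label{lem.ergodic}
If $x \in M$ satisfies $\de(x) = x \ot 1$ or $\de(x) = 1 \ot x$, then $x \in \C 1$.
\end{lemma}
\begin{proof}
Since $R$ interchanges the two conditions, we only consider $F = \{x \mid \de(x)
= x \ot 1\}$. This is a $\tau$-invariant von Neumann subalgebra. Its
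$\tau$-analytic elements therefore form a $\si$-weakly dense unital
$^*$-subalgebra $F_0$.

Let $x \in F_0$, let $\xi \in D(Q^{1/2})$ be non-zero and let $\zeta \in H$. Then
$\pi(x^*)\xi \in D(Q^{1/2})$. From $W^*(1 \ot x) = (x \ot 1)W^*$ we get
$C(\xi,x\zeta) = C(\pi(x^*)\xi,\zeta)$. By lemma \ref{lem.HS},
$$\|Q^{1/2}\xi\|\,\|x\zeta\| = \|Q^{1/2}\pi(x^*)\xi\|\,\|\zeta\| .$$
So $x^*x$ is a scalar for every $x \in F_0$. By polarization, $F_0 = \C 1$.
\end{proof}

\section{The construction of the Haar weights}\label{sec.haar}

We first construct a semi-finite invariant weight on the von Neumann algebra $N =
B(K) \ot M$, which acts on $K \ot H$. Then we determine how its modular group
interacts with $\de$, and use this to pass from $N$ to $M$.

\smallskip

For $\om \in M_*$ and $X \in N$ we write
$$\lambda(\om) = 1 \ot (\om \ot \io)(W) \in B(K \ot H), \qquad
\om * X = (\io \ot \om \ot \io)(\io \ot \de)(X) \in N .$$
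Slicing the first leg and applying lemma \ref{lem.ergodic}, we see that
\begin{equation}\label{fixed}
B(K) \ot 1 = \{X \in N \mid \om * X = \om(1)X \text{ for all } \om \in \cA\}.
\end{equation}

\subsection*{An invariant weight on $N$}

Put $W^\pi = (\pi \ot \io)(W)$ and regard $V$ as an operator on $K \ot H$. Fix a
unit vector $\zeta \in H$ and define the isometry
$$v : K \to K \ot H : v\xi = V^*(W^\pi)^*(\xi \ot \zeta).$$
The computation that follows is of the kind used in \cite{BS} for
Takesaki--Takai duality.

\begin{lemma}\label{lem.v}
We have $\lambda(\om)\,v = v\,(\io \ot \om)(V)$ for all $\om \in M_*$.
\end{lemma}
\begin{proof}
We work in $B(K) \ot M \ot B(H)$. Computing $(\io \ot \de)(V)$ and $((\pi \ot
\io)\de \ot \io)(W)$ in two ways each, we find
$$W_{23}^*V_{13}W_{23} = V_{12}V_{13}, \qquad
V_{12}W^\pi_{13}V_{12}^* = W^\pi_{13}W_{23}.$$
So $Y = W^\pi V$ satisfies
$$Y_{13}W_{23} = W^\pi_{13}W_{23}V_{12}V_{13} = V_{12}Y_{13}.$$
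Applying $\om$ to the middle leg gives $\lambda(\om)Y^* = Y^*((\io \ot \om)(V)
\ot 1)$. Now evaluate on $\xi \ot \zeta$.
\end{proof}

Define a normal weight $\Phi$ on $N$ by
$$\Phi(X) = \Tr_Q(v^*Xv), \qquad X \in N^+ .$$
For $X \in \cN_\Phi$, let $\la(X) \in K \ot H \ot \bar K$ be the
Hilbert--Schmidt operator extending $XvQ^{1/2}$. Then $\|\la(X)\|^2 =
\Phi(X^*X)$, and $\la$ is a left $N$-module map.

\begin{lemma}\label{lem.semifinite}
The weight $\Phi$ is semi-finite.
\end{lemma}
\begin{proof}
Let $\xi \in D(Q^{1/2})$ be a unit vector and $P_\xi$ the projection onto
$\C\xi$. The projection $X = V^*(P_\xi \ot 1)V$ belongs to $N$. For $f \in
D(Q^{1/2})$ we have
$$XvQ^{1/2}f = V^*(P_\xi \ot 1)(W^\pi)^*(Q^{1/2}f \ot \zeta) =
V^*(\xi \ot C(\xi,\zeta)f).$$
So $X \in \cN_\Phi$ by lemma \ref{lem.HS}. Hence $V^*(P \ot 1)V \in \cN_\Phi$
whenever $P$ is the projection onto a finite-dimensional subspace of
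$D(Q^{1/2})$. These projections increase to $1$.
\end{proof}

Put $V^c = \chi(V)^c \in M \ot B(\bar K)$ and
$$U = V^c_{14}W_{13} \in M \ot B(K \ot H \ot \bar K), \qquad
L(\om) = (\om \ot \io)(U^*).$$
By lemma \ref{lem.compat}, $U$ is a compatible unitary and
\begin{equation}\label{adjoint}
L(\om)^* = L((\bar\om R)_{i/2}) \qquad \text{for all } \om \in \cA .
\end{equation}

\begin{proposition}\label{prop.inv}
Let $X \in \cN_\Phi$ and $\om \in M_*$. Then $\om * X \in \cN_\Phi$ and
$$\la(\om * X) = L(\om)\la(X).$$
If $\om$ is positive, then $\Phi(\om * (X^*X)) = \om(1)\,\Phi(X^*X)$.
\end{proposition}
\begin{proof}
Using a standard representation of $M$, write $\om = \om_{\xi,\eta}$, and let
$(e_k)$ be an orthonormal basis of the representation space. Put
$$a_k = 1 \ot (\om_{e_k,\eta} \ot \io)(W^*), \qquad
b_k = (\io \ot \om_{\xi,e_k}R)(V^*).$$
Since $W$ implements $\de$, formula (\ref{slice}) gives $\om * X = \sum_k a_k X
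\lambda(\om_{\xi,e_k})$. Let $f \in D(Q^{1/2})$. Lemma \ref{lem.v} and
proposition \ref{prop.V}(4) give
$$(\om * X)vQ^{1/2}f = \sum_k a_k Xv\,(\io \ot \om_{\xi,e_k})(V)Q^{1/2}f
= \sum_k a_k \la(X) b_k f .$$
Now $b_k^\top = (\om_{\xi,e_k} \ot \io)((V^c)^*)$. So, by (\ref{slice}), the sum
$\sum_k a_k \ot b_k^\top$ converges strongly to $L(\om)$. In other words, $\sum_k
a_k\la(X)b_k$ converges to $L(\om)\la(X)$ in the Hilbert--Schmidt norm. This
proves the first claim.

If $\om$ is positive we can take $\eta = \xi$. Then
$$\om * (X^*X) = \sum_k (\om_{\xi,e_k} * X)^*(\om_{\xi,e_k} * X).$$
Since $\Phi$ is normal,
$$\Phi(\om * (X^*X)) = \sum_k \|L(\om_{\xi,e_k})\la(X)\|^2 =
\|U^*(\xi \ot \la(X))\|^2 = \om(1)\,\Phi(X^*X). \qedhere$$
\end{proof}

\begin{lemma}\label{lem.support}
The support of $\Phi$ is of the form $s = s_0 \ot 1$, with $s_0$ a non-zero
projection in $B(K)$.
\end{lemma}
\begin{proof}
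For $X \in N$ we have $\Phi(X^*X) = 0$ if and only if $Xv = 0$. So the support
$s$ is the smallest projection in $N$ with $sv = v$, and it is non-zero. Put $q =
1-s$. Then $\la(q) = 0$, so $\la(\om * q) = 0$ and thus $(\om * q)s = 0$ for all
$\om \in M_*$. In $B(K) \ot M \ot B(H)$ this reads $W_{23}^*q_{13}W_{23}s_{13} =
0$. Hence $q\lambda(\om)s = 0$ for all $\om$.

By lemma \ref{lem.compat}, $\lambda(\cA)$ is closed under adjoints. Therefore $s$
commutes with $\lambda(\cA)$, and $s_{13}$ commutes with $W_{23}$. This means
that $\om * s = \om(1)s$ for all $\om$, and equation (\ref{fixed}) applies.
\end{proof}

\subsection*{The modular group}

Put $K_0 = s_0K$ and $N_0 = sNs = B(K_0) \ot M$. Since $\Phi(X) = \Phi(sXs)$ for
$X \in N^+$, the restriction $\Phi_0$ of $\Phi$ to $N_0$ is n.s.f. The closure
$H_0$ of $\la(\cN_{\Phi_0})$ is a GNS-space for $\Phi_0$. Let $T$ be the closure
of $\la(X) \mapsto \la(X^*)$ on $\la(\cN_{\Phi_0} \cap \cN_{\Phi_0}^*)$. Let
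$\nabla = T^*T$, and let $\si$ be the modular group of $\Phi_0$.

We have $\om * N_0 \subseteq N_0$, so $H_0$ is invariant under every $L(\om)$.
From now on $L(\om)$ denotes the restriction to $H_0$. Equation (\ref{adjoint})
remains valid for these restrictions.

\begin{proposition}\label{prop.modular}
We have $\si_t(\om * X) = \om_{-t} * \si_t(X)$ for all $t \in \R$, $\om \in \cA$
and $X \in N_0$.
\end{proposition}
\begin{proof}
Let $\om \in \cA$. From $(\om * X)^* = \bar\om * X^*$ and proposition
\ref{prop.inv} we get
$$L(\bar\om)\,T \subseteq T\,L(\om).$$
Taking adjoints, $L(\mu)^*T^* \subseteq T^*L(\bar\mu)^*$ for every $\mu \in \cA$.
Choose $\mu = (\bar\om)_{-i/2}R$. By equation (\ref{adjoint}), $L(\mu)^* =
L(\om_i)$ and $L(\bar\mu)^* = L(\bar\om)$. Therefore
\begin{equation}\label{nabla}
L(\om_i)\,\nabla \subseteq T^*L(\bar\om)\,T \subseteq \nabla\,L(\om).
\end{equation}

Let $\xi,\eta \in H_0$ lie in the spectral subspace of $\log\nabla$ of a bounded
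interval. Consider the entire function
$$f(z) = \langle L(\om_z)\nabla^{-iz}\xi,\nabla^{-i\bar z}\eta \rangle .$$
Applying (\ref{nabla}) to $\om_z$ gives
$$f(z+i) = \langle L((\om_z)_i)\nabla\,\nabla^{-iz}\xi,
\nabla^{-1}\nabla^{-i\bar z}\eta \rangle = f(z).$$
The norms of $\om_z$, $\nabla^{-iz}\xi$ and $\nabla^{-i\bar z}\eta$ depend only
on $\operatorname{Im} z$. So $f$ is bounded on the strip $0 \leq
\operatorname{Im} z \leq 1$, and hence constant. This gives
$\nabla^{it}L(\om_t)\nabla^{-it} = L(\om)$. Replacing $\om$ by $\om_{-t}$, we get
for $X \in \cN_{\Phi_0}$ that
$$\la(\si_t(\om * X)) = \nabla^{it}L(\om)\la(X) =
L(\om_{-t})\nabla^{it}\la(X) = \la(\om_{-t} * \si_t(X)).$$
As $\Phi_0$ is faithful, the proposition holds for $X \in \cN_{\Phi_0}$. It
extends to $N_0$ by $\si$-weak continuity.
\end{proof}

\subsection*{From $N$ to $M$}

\begin{proof}[Proof of theorem \ref{thm.haar}]
By proposition \ref{prop.modular} and equation (\ref{fixed}), the group $\si$
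leaves $B(K_0) \ot 1$ globally invariant. Every $\si$-weakly continuous
one-parameter group of automorphisms of $B(K_0)$ is implemented by a strongly
continuous unitary group (example 3.2.35 of \cite{BR}). So there is a
self-adjoint operator $h$ in $K_0$ such that
$$\si_t(a \ot 1) = e^{ith}ae^{-ith} \ot 1, \qquad a \in B(K_0).$$
Choose a unit vector $\eta$ in the spectral subspace of $h$ of a bounded
interval, and put $e = P_\eta \ot 1$. The function
$$z \mapsto \langle \,\cdot\,, e^{i\bar z h}\eta \rangle\, e^{izh}\eta \ot 1$$
is entire and extends $t \mapsto \si_t(e)$. It follows that $e\,\cN_{\Phi_0}\,e
\subseteq \cN_{\Phi_0}$.

Now define
$$\vfi(x) = \Phi_0(P_\eta \ot x), \qquad x \in M^+ .$$
This is a normal faithful weight on $M$. It is semi-finite, because
$e\,\cN_{\Phi_0}\,e$ is $\si$-weakly dense in $eN_0e = P_\eta \ot M$ and is
contained in $P_\eta \ot \cN_\vfi$. Since
$$\om * (P_\eta \ot x) = P_\eta \ot (\om \ot \io)\de(x),$$
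proposition \ref{prop.inv} shows that $\vfi$ is left invariant. Finally, $\de R =
\chi(R \ot R)\de$ implies that the n.s.f.\ weight $\psi = \vfi R$ is right
invariant.
\end{proof}

The proof gives the Haar weight explicitly. Define $v_\eta : K \to H$ by $\langle
v_\eta\xi,\zeta' \rangle = \langle v\xi,\eta \ot \zeta' \rangle$. Then
$$\vfi(x) = \Tr_Q(v_\eta^*\,x\,v_\eta), \qquad x \in M^+ .$$

\section{Multiplicative unitaries with closable antipodes}

In this section we start from an arbitrary multiplicative unitary $W$ on $H \ot
H$, so $W_{12}W_{13}W_{23} = W_{23}W_{12}$. We construct $R$ and $\tau$ from a
closability assumption and then apply theorem \ref{thm.haar}. Write
$$w(\mu) = (\io \ot \mu)(W), \qquad A = \{w(\mu) \mid \mu \in B(H)_*\}, \qquad
\hat A = \{(\om \ot \io)(W) \mid \om \in B(H)_*\},$$
without taking closures. The operator $\hat W = \Sigma W^*\Sigma$ is again a
multiplicative unitary.

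\begin{definition}\label{def.closable}
The antipode of $W$ is called closable if the $\si$-weak closure of
$$\bigl\{\bigl((\io \ot \mu)(W),(\io \ot \mu)(W^*)\bigr) \mid \mu \in B(H)_*\bigr\}$$
in $B(H) \oplus B(H)$ contains no pair $(0,y)$ with $y \neq 0$. The dual antipode
of $W$ is called closable if the antipode of $\hat W$ is closable.
\end{definition}

The pair $(\om',-\bar\om)$ annihilates this subspace exactly when $(\om' \ot
\io)(W) = (\om \ot \io)(W)^*$. So, by the Hahn--Banach theorem, the antipode is
closable if and only if
\begin{equation}\label{dense}
\{\om \in B(H)_* \mid (\om \ot \io)(W)^* \in \hat A\} \quad
\text{is norm dense in } B(H)_* .
\end{equation}

\begin{theorem}\label{thm.closable}
For a multiplicative unitary $W$ the following are equivalent.
\begin{enumerate}
\item The antipode and the dual antipode of $W$ are closable.
\item The $\si$-weak closure $M$ of $A$ is a von Neumann algebra, and $\de(x) =
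W^*(1 \ot x)W$ makes it a von Neumann algebraic quantum group.
\item There is a von Neumann algebraic quantum group, with multiplicative unitary
$W_r$, and there are faithful representations $\rho$ and $\hat\rho$ on $H$ of its
von Neumann algebra and of the dual von Neumann algebra, such that $W = (\rho \ot
\hat\rho)(W_r)$.
\end{enumerate}
\end{theorem}

The proof takes the rest of this section.

\subsection*{Implementing the antipodes}

Assume (1). The pentagon equation gives
\begin{equation}\label{product}
w(\mu)w(\nu) = w\bigl(y \mapsto (\mu \ot \nu)(W(y \ot 1)W^*)\bigr).
\end{equation}
So $A$ is an algebra, and so is $\hat A$ by symmetry. Both act non-degenerately,
because $W$ is unitary. By (\ref{dense}) for $W$ and $\hat W$, the sets $\hat A
\cap \hat A^*$ and $A \cap A^*$ are dense in $\hat A$ and $A$. Hence the
$\si$-weak closures $\hat M$ and $M$ are von Neumann algebras, and $W \in M \ot
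\hat M$. With $\de(x) = W^*(1 \ot x)W$, the pentagon equation reads $(\de \ot
\io)(W) = W_{13}W_{23}$. It follows that $\de$ maps $M$ into $M \ot M$ and is
coassociative. So condition (2) of definition \ref{def.meas} holds.

\smallskip

In \cite{KV1} the antipode is implemented by an antilinear operator that is built
from the Haar weights. We obtain such an operator from real subspaces instead,
using the correspondence of \cite{RV} between real subspaces and closed
involutions.

\begin{lemma}\label{lem.G}
There exist a faithful representation of $M$ on a Hilbert space $K$ and a closed
densely defined antilinear operator $G$ in $K$ such that $G = G^{-1}$ and
$$w(\bar\mu)\,G \subseteq G\,w(\mu) \qquad \text{for all } \mu \in B(H)_* .$$
\end{lemma}
\begin{proof}
By equation (\ref{product}), $A_h = \{w(\mu) \mid \mu = \bar\mu\}$ is a real
algebra, and clearly $A = A_h + iA_h$. Let $\cS$ be the set of $\om \in M_*$ for
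which $(\om \ot \io)(W)$ is self-adjoint. If $(\om \ot \io)(W)^* = (\om' \ot
\io)(W)$, then $\om + \om'$ and $i(\om - \om')$ belong to $\cS$. So $\cS$ spans a
dense subspace of $M_*$ by (\ref{dense}). Every $\om \in \cS$ is real on $A_h$,
because $\om(w(\mu)) = \mu((\om \ot \io)(W))$.

Fix $\om \in \cS$. Write its polar decomposition as $\om = |\om|(\,\cdot\,u)$,
with $u^*u$ the support of $|\om|$. Let $K_\om$ be the GNS-space of $|\om|$, with
cyclic vector $\eta$, and put $\xi = u\eta$. Then $\om = \om_{\xi,\eta}$, and
$\xi$ is cyclic as well since $u^*\xi = \eta$.

Let $E$ be the closure of $A_h\xi$. This is a closed real subspace with $A_hE
\subseteq E$, and $E + iE$ is dense in $K_\om$. For $a,b \in A_h$, the number
$\langle a\xi,b^*\eta \rangle = \om(ba)$ is real. So a vector in $E \cap iE$ is
orthogonal to $A_h^*\eta$. The linear span $A^*\eta$ of this set is dense, and
hence $E \cap iE = \{0\}$. We can therefore define
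$$G_\om(x + iy) = x - iy, \qquad x,y \in E.$$
This is a closed densely defined antilinear operator, equal to its inverse, with
$aG_\om \subseteq G_\om a$ for $a \in A_h$. By antilinearity, $w(\bar\mu)G_\om
\subseteq G_\om w(\mu)$ for all $\mu$.

Finally take the direct sum over all $\om \in \cS$. The resulting representation
is faithful because $\cS$ separates $M$.
\end{proof}

Applying the lemma to $\hat W$ gives a faithful representation of $\hat M$ on a
Hilbert space $L$ and a closed densely defined antilinear operator $T = T^{-1}$
in $L$ such that
$$(\bar\om \ot \io)(W^*)\,T \subseteq T\,(\om \ot \io)(W^*) \qquad
\text{for all } \om \in M_* .$$
Write the polar decompositions as $G = IQ^{1/2}$ and $T = J\nabla^{1/2}$. Since
$G = G^{-1}$, we have $I^2 = 1$ and $IQI = Q^{-1}$, and likewise for $J$ and
$\nabla$. The next step follows the method of section 5 of \cite{KV1}.

\begin{proposition}\label{prop.polar}
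On $K \ot L$, the unitary $W$ commutes with $Q \ot \nabla$, and $(I \ot J)W =
W^*(I \ot J)$.
\end{proposition}
\begin{proof}
Let $F$ be the closure of the algebraic tensor product of $G$ and $T$. Then $F =
(I \ot J)(Q \ot \nabla)^{1/2}$ and $F = F^{-1}$. Moreover $F^*$ is the closure of
the algebraic tensor product of $G^*$ and $T^*$. For $\xi \in D(G)$, $\eta \in
D(T)$, $\xi' \in D(G^*)$ and $\eta' \in D(T^*)$ we have
\begin{align*}
\langle W^*(G\xi \ot T\eta),\xi' \ot \eta' \rangle
&= \langle T(\om_{\xi',G\xi} \ot \io)(W^*)\eta,\eta' \rangle
= \langle T^*\eta',(\om_{\xi',G\xi} \ot \io)(W^*)\eta \rangle \\
&= \langle (\io \ot \om_{T^*\eta',\eta})(W)\,G\xi,\xi' \rangle
= \langle G\,(\io \ot \om_{\eta,T^*\eta'})(W)\xi,\xi' \rangle \\
&= \langle G^*\xi' \ot T^*\eta',W(\xi \ot \eta) \rangle .
\end{align*}
Hence $W^*F \subseteq FW$. Taking inverses gives $FW \subseteq W^*F$, so $FW =
W^*F$. Both claims now follow from the uniqueness of the polar decomposition.
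\end{proof}

\begin{proof}[Proof of $(1) \Rightarrow (2)$ in theorem \ref{thm.closable}]
On $B(K)$ define $\tau_t = \Ad Q^{it}$ and $R(x) = Ix^*I$. On $B(L)$ define
$\hat\tau_t = \Ad\nabla^{it}$ and $\hat R(y) = Jy^*J$. Then $R^2 = \io$ and
$R\tau_t = \tau_t R$. Proposition \ref{prop.polar} says that
$$(\tau_t \ot \hat\tau_t)(W) = W, \qquad (R \ot \hat R)(W) = W.$$
Letting $\mu$ now run through $B(L)_*$, we get $\tau_t(w(\mu)) =
w(\mu\hat\tau_{-t})$ and $R(w(\mu)) = w(\mu\hat R)$. So $\tau_t$ and $R$ restrict
to $M$.

We have $\de(w(\mu)) = (\io \ot \io \ot \mu)(W_{13}W_{23})$. The element
$W_{13}W_{23}$ is fixed by $\tau_t \ot \tau_t \ot \hat\tau_t$, and $R \ot R \ot
\hat R$ sends it to $W_{23}W_{13}$. Hence $\de\tau_t = (\tau_t \ot \tau_t)\de$
and $\de R = \chi(R \ot R)\de$ on $A$, and therefore on $M$.

Since $w(\bar\mu)^* = (\io \ot \mu)(W^*)$, lemma \ref{lem.G} can be rewritten as
$$R((\io \ot \mu)(W^*))\,Q^{1/2} \subseteq Q^{1/2}\,(\io \ot \mu)(W).$$
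By (B), this is condition (3) of definition \ref{def.meas}. So $(M,\de)$ is a
measurable quantum group, and theorem \ref{thm.haar} applies.
\end{proof}

\subsection*{Comparison with the regular corepresentation}

The following proposition is known: see proposition A.10 of \cite{BS} and the
remark after the definition of covariant pairs in \cite{BSV}. We include the
short proof.

\begin{proposition}\label{prop.regular}
Let $(M,\de)$ be a von Neumann algebraic quantum group, with multiplicative
unitary $W_r$ on its GNS-space $H_r$. Suppose that $M \subseteq B(H)$ and that
$W$ satisfies condition (2) of definition \ref{def.meas}. Then $W = (\io \ot
\hat\rho)(W_r)$ for a faithful representation $\hat\rho$ of the dual von Neumann
algebra on $H$.
\end{proposition}
\begin{proof}
Let $V_r$ be the unitary associated with the right Haar weight, and put $Y =
\Sigma V_r\Sigma$. Then $\chi\de(x) = Y(1 \ot x)Y^*$ for $x \in M$. By corollary
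2.2 and proposition 2.15 of \cite{KV2}, we have $Y = (1 \ot u_0)W_r(1 \ot u_0^*)$
for a unitary $u_0$. In particular, $(\de \ot \io)(Y) = Y_{13}Y_{23}$.

In $M \ot B(H) \ot B(H_r)$ we therefore have
$$W_{12}^*Y_{23}W_{12} = Y_{13}Y_{23}, \qquad Y_{13}W_{32}Y_{13}^* = W_{32}W_{12},$$
where $M$ acts on $H$ in the second leg and on $H_r$ in the third. Consequently
$$Y_{23}W_{12}Y_{23}^* = W_{12}Y_{13} = W_{32}^*Y_{13}W_{32}.$$
So $W_{12} = u_{23}^*(W_r)_{13}u_{23}$ for a unitary $u$ on $H \ot H_r$. Slicing
the first leg shows that $u^*(1 \ot y)u \in B(H) \ot 1$ for every $y$ in the dual
von Neumann algebra. Define $\hat\rho$ by $\hat\rho(y) \ot 1 = u^*(1 \ot y)u$.
\end{proof}

\begin{proof}[End of the proof of theorem \ref{thm.closable}]
The implication $(2) \Rightarrow (3)$ is proposition \ref{prop.regular}.

Assume (3). The antipode of a von Neumann algebraic quantum group is $\si$-weakly
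closed and sends $(\io \ot \mu)(W_r)$ to $(\io \ot \mu)(W_r^*)$. The subspace in
definition \ref{def.closable} lies in the image of its graph under $\rho \oplus
\rho$, so the antipode of $W$ is closable. The dual quantum group has
multiplicative unitary $\Sigma W_r^*\Sigma$, by proposition 2.15 of \cite{KV2}.
So the same argument applies to $\hat W$.
\end{proof}

\section{The C$^*$-algebraic quantum group and modular multiplicative unitaries}

We now return to the two problems of the introduction. The first corollary is the
quantum version of Mackey's theorem.

\begin{corollary}\label{cor.cstar}
Let $(M,\de)$ be a measurable quantum group, with $W$ as in definition
\ref{def.meas}. The norm closure of $\{(\io \ot \mu)(W) \mid \mu \in B(H)_*\}$ is
a $\si$-weakly dense C$^*$-subalgebra of $M$. With the restriction of $\de$, it
is a reduced C$^*$-algebraic quantum group in the sense of \cite{KV1}.
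\end{corollary}
\begin{proof}
Theorem \ref{thm.haar} and proposition \ref{prop.regular} give $W = (\io \ot
\hat\rho)(W_r)$ with $\hat\rho$ faithful. So $W$ and $W_r$ have the same set of
slices $(\io \ot \mu)(\,\cdot\,)$. For $W_r$, the statement is proposition 1.7 of
\cite{KV2} together with the remarks after its proof.
\end{proof}

A multiplicative unitary $W$ on a separable Hilbert space $H$ is \emph{modular}
\cite{SW1} if there are strictly positive operators $Q$, $\hat Q$ in $H$ and a
unitary $\tilde W$ on $\bar H \ot H$ such that $W$ commutes with $\hat Q \ot Q$
and
$$\langle W(\xi \ot \eta),\xi' \ot \eta' \rangle =
\langle \tilde W(\overline{\xi'} \ot Q^{-1}\eta),\bar\xi \ot Q\eta' \rangle$$
for all $\xi,\xi' \in H$, $\eta \in D(Q^{-1})$ and $\eta' \in D(Q)$. It is
\emph{manageable} \cite{W1} if one can take $\hat Q = Q$.

\begin{corollary}\label{cor.modular}
Every modular multiplicative unitary $W$, and in particular every manageable one,
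satisfies the conditions of theorem \ref{thm.closable}. The norm closures of $A$
and $\hat A$, with the comultiplications $x \mapsto W^*(1 \ot x)W$ and $y \mapsto
W(y \ot 1)W^*$, are reduced C$^*$-algebraic quantum groups. In particular, they
have faithful left and right Haar weights.
\end{corollary}
\begin{proof}
Let $B$ be the norm closure of $\hat A$. Theorem 2.3 of \cite{SW1} states that
$B$ is a C$^*$-algebra, that $\tau_t = \Ad Q^{2it}$ is a one-parameter group of
automorphisms of $B$, and that there is an involutive normal anti-automorphism
$R$ of $B$ such that
$$R\tau_{i/2}((\om \ot \io)(W)) = (\om \ot \io)(W^*) \qquad
\text{for all } \om \in B(H)_* .$$
Both $R$ and $\tau$ extend to the $\si$-weak closure of $B$. There $R\tau_{i/2}$
is injective and has a $\si$-weakly closed graph. So the dual antipode of $W$ is
closable. By proposition 2.2 of \cite{SW1}, $\hat W$ is modular too, so the
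antipode of $W$ is closable as well.

The proof of theorem \ref{thm.closable} shows that $W$ and $\hat W$ both define
measurable quantum groups, to which corollary \ref{cor.cstar} applies. The
comultiplication obtained from $\hat W$ is the flip of $y \mapsto W(y \ot 1)W^*$.
Flipping only interchanges the left and right Haar weights.
\end{proof}

Conversely, the multiplicative unitary of a locally compact quantum group is
manageable \cite{KV1}. So, for separable C$^*$-algebras, the quantum groups of
\cite{W1,SW1,SW2} are precisely the reduced C$^*$-algebraic quantum groups of
\cite{KV1}.

\smallskip

Two questions are not answered here. The first is whether closability of one
antipode implies closability of the other. The second is whether the conditions
of theorem \ref{thm.closable} hold as soon as the $\si$-weak closures of $A$ and
$\hat A$ are self-adjoint. A positive answer to the second would give Haar
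weights for all regular multiplicative unitaries of \cite{BS}. For those, theorem
\ref{thm.closable} reduces the existence of Haar weights to the density condition
(\ref{dense}) for $W$ and $\hat W$.

\end{document}
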